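\documentclass{amsart}
\usepackage{amsfonts, amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\def\vac{|0\rangle}
\def\CC{\mathbb{C}}
\def\QQ{\mathbb{Q}}
\def\ZZ{\mathbb{Z}}
\def\g{\mathfrak{g}}
\def\fa{\mathfrak{a}}
\def\fb{\mathfrak{b}}
\def\fc{\mathfrak{c}}
\def\fn{\mathfrak{n}}
\def\la{\lambda}
\def\ga{\gamma}
\def\De{\Delta}
\def\ep{\varepsilon}
\def\af{\mathbf{a}}
\def\D{\mathcal{D}}
\def\E{\mathcal{E}}
\def\N{\mathcal{N}}
\def\Wf{W_{\mathrm{f}}}
\def\Sf{S_{\mathrm{f}}}
\def\fW{{}^{\mathrm{f}}W}
\def\fWf{{}^{\mathrm{f}}W^{\mathrm{f}}}
\DeclareMathOperator{\End}{End}
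\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\IC}{IC}

\begin{document}

\title{Relations in Simple Affine Vertex Algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the maximal graded ideal of a universal affine vertex algebra
is finitely generated, for every finite-dimensional Lie algebra and every
level. Hence all simple affine vertex algebras are finitely presented.
\end{abstract}

\maketitle

\setcounter{section}{-1}
\section{Introduction}

A vertex algebra with finitely many strong generators is in many ways similar
to a finitely generated commutative algebra, but it has no Hilbert basis
theorem. An ideal need not be finitely generated even in the algebra of
differential polynomials in one variable. Thus, when a vertex algebra is
defined as the simple quotient of a universal one, it is not clear that it can
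be given by finitely many relations.

The basic case is that of currents. Let $\g$ be a finite-dimensional complex
Lie algebra with an invariant symmetric bilinear form $B$. The
\emph{universal affine vertex algebra} $V(\g,B)$ is generated by fields
$a(z)=\sum a_nz^{-n-1}$, $a\in\g$, subject to
\begin{equation}\label{eq:aff}
[a_m,b_n]=[a,b]_{m+n}+m\,\delta_{m,-n}B(a,b)\,.
\end{equation}
It has a unique maximal graded ideal $N(\g,B)$, and the quotient $L(\g,B)$ is
the \emph{simple affine vertex algebra}. When $\g$ is simple and $B$ is $k$
times the normalized invariant form, these are denoted by $V^k(\g)$, $N_k(\g)$
and $L_k(\g)$.

For example, if $k$ is a non-negative integer, then $L_k(\g)$ is defined by
\eqref{eq:aff} and the single relation $e_\theta(z)^{k+1}=0$, where $\theta$
is the highest root. One relation suffices also at every admissible level
\cite{KW}. At non-admissible levels more relations may be needed, and the
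problem is whether their number is always finite. The formula for $\Ext^1$
between irreducible highest weight modules does not decide this. It expresses
the relations through the edges at one vertex of the $W$-graph of an affine
Weyl group, and such a graph can have vertices of infinite valence \cite{L1}.

Our main result is that $N(\g,B)$ is finitely generated for all $\g$ and $B$
(Theorem~\ref{thm:main}). For simple $\g$ we obtain more. The number of
generators is bounded independently of $k$, and for $k+h^\vee=p/q>0$ their
weights with respect to $\g$ depend only on $p$ and on whether the lacing
number divides $q$ (Theorem~\ref{thm:simple}). Finite generation passes to the
quantum Hamiltonian reductions at non-critical level (Corollary~\ref{cor:W}).

After a reduction to simple $\g$, the proof has two parts. We show that a
minimal coset representative $x$ is joined in the $W$-graph to only finitely
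many minimal coset representatives $y$ with $\af(y)\ge\af(x)$, where $\af$ is
Lusztig's function (Theorem~\ref{thm:mu}). Then we show that the vacuum has
the least value of $\af$ among all irreducible subquotients of $V^k(\g)$
(Proposition~\ref{prop:top}).

The levels for which $N_k(\g)=0$ were found in \cite{GK}, and the critical
level is covered by \cite{FF,FG}. At the remaining non-admissible levels, the
results known to us concern particular algebras or series, and rest on
explicit singular vectors (see e.g.\ \cite{AP,AM1,AM2}). A conjectural
description of the irreducible $L_k(\g)$-modules in terms of cells is given in
\cite{SYZ}; we do not use it. Besides the theory of cells, we rely on
Bezrukavnikov's equivalence \cite{B} and on the Koszul duality for affine
category $\mathcal O$ \cite{F,SVV}.

\section{Affine Vertex Algebras}\label{sec:aff}

Let $\hat\g$ be the Lie algebra \eqref{eq:aff}, whose central element will
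always act as $1$, and let $\g_+=t\g[t]$. Then $V=V(\g,B)$ is the
$\hat\g$-module induced from the trivial $\g[t]$-module $\CC\vac$ (see
\cite{K}). It is graded by $\deg\vac=0$, $\deg a_n=-n$, and its homogeneous
components are finite dimensional. The translation operator is defined by
$T\vac=0$, $[T,a_n]=-na_{n-1}$. An \emph{ideal} of $V$ is the same as a
$T$-invariant $\hat\g$-submodule.

Denote by $\ep\colon V\to\CC$ the projection onto the component of degree $0$,
and let
\begin{equation}\label{eq:N}
N(\g,B)=\{v\in V \mid \ep(uv)=0 \text{ for all } u\in U(\g_+)\}\,.
\end{equation}
We omit $B$ from the notation when it is understood.

\begin{lemma}\label{lem:N}
{\rm(a)} $N(\g)$ is the largest proper graded submodule of $V$. It is
invariant under $T$ and under all derivations of $\g$ that preserve $B$.

{\rm(b)} If $\g$ is an orthogonal direct sum of ideals $\g_1$ and $\g_2$, then
$V(\g)=V(\g_1)\otimes V(\g_2)$ and
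$N(\g)=N(\g_1)\otimes V(\g_2)+V(\g_1)\otimes N(\g_2)$.
\end{lemma}
\begin{proof}
Since $\ep(a_nV)=0$ for $n\le0$, we may replace $U(\g_+)$ by $U(\hat\g)$ in
\eqref{eq:N}. This gives the first assertion. If $D$ is either $T$ or the
operator induced by a derivation, then $N(\g)+DN(\g)$ is a graded submodule
contained in $\ker\ep$, which gives the second. Part (b) holds because the
pairing $(u,v)\mapsto\ep(uv)$ for $\g$ is the tensor product of the pairings
for $\g_1$ and $\g_2$.
\end{proof}

\begin{example}\label{ex:heis}
Let $\g\ne0$ be abelian. If $B$ is non-degenerate, then $N(\g)=0$. If $B=0$,
then $V$ is an algebra of differential polynomials and $N(\g)$ is generated by
$\g$. In this case the square of $N(\g)$ is not a finitely generated ideal,
because its quadratic part has infinite rank over $\CC[T]$.
\end{example}

For simple $\g$ we normalize the invariant form by $(\theta,\theta)=2$. We
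denote by $h^\vee$ the dual Coxeter number, by $r\in\{1,2,3\}$ the lacing
number, and by $\rho$ the half-sum of the positive roots.

\begin{example}\label{ex:gen}
Let $\g$ be simple and $N_k(\g)\ne0$. The lowest component of $N_k(\g)$, of
degree $n>0$ say, contains a singular vector of a dominant integral weight
$\nu$. The Sugawara construction gives $2n(k+h^\vee)=(\nu,\nu+2\rho)$. Hence
$N_k(\g)=0$ unless $k+h^\vee\in\QQ_{\ge0}$.
\end{example}

\begin{example}\label{ex:crit}
For $k=-h^\vee$, the center of $V^k(\g)$ is an algebra of differential
polynomials in $\operatorname{rank}\g$ homogeneous vectors \cite{FF}, and the
quotient of $V^k(\g)$ by the ideal generated by these vectors is irreducible
\cite{FG}. So this ideal is $N_k(\g)$.
\end{example}

\section{Reduction to Simple Lie Algebras}\label{sec:red}

Assume that $B$ is non-degenerate, and let $\fa$ be an ideal of $\g$ with
$B(\fa,\fa)=0$. Then $\fb=\fa^\perp$ is an ideal containing $\fa$, and
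$[\fa,\fb]=0$ by invariance of $B$. The form $B$ induces a non-degenerate form
on $\g'=\fb/\fa$. This is the usual inductive step in the theory of Lie
algebras with an invariant form (cf.\ \cite{MR}).

\begin{proposition}\label{prop:iso}
If the ideal $N(\g')$ is finitely generated, then so is $N(\g)$.
\end{proposition}

We introduce an increasing filtration of $\hat\g$ and of $V(\g)$ by giving the
modes of elements of $\fa$, $\fb$, $\g$ the orders $-1$, $0$, $1$,
respectively; the central element and $\vac$ have order $0$. It is finite on
each homogeneous component of $V(\g)$ and is preserved by $T$. The associated
graded of $\hat\g$ is the affinization of the orthogonal sum $\g'\oplus\fc$,
where $\fc=\fa\oplus\g/\fb$ is abelian and carries the non-degenerate form
pairing its two summands. By the Poincar\'e--Birkhoff--Witt theorem,
\begin{equation}\label{eq:gr}
\gr V(\g)=V(\g')\otimes V(\fc)\,,\qquad
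\gr_{-j}V(\fb)=V(\g')\otimes S^j\bigl(t^{-1}\fa[t^{-1}]\bigr)\,.
\end{equation}
Here $V(\fb)$ is viewed as a subspace of $V(\g)$. It is $\g_+$-invariant and
consists of vectors of order $\le0$. The natural homomorphism
$\pi\colon V(\fb)\to V(\g')$ takes a vector to its symbol of order $0$.

\begin{lemma}\label{lem:lift}
Every homogeneous $v'\in N(\g')$ is of the form $\pi(v)$ for a homogeneous
$v\in N(\g)\cap V(\fb)$.
\end{lemma}
\begin{proof}
Let $M$ be the span of the homogeneous $U(\fb_+)$-linear maps
$U(\g_+)\to V(\g')$, and define a graded map
\begin{equation*}
\Phi\colon V(\fb)\to M\,,\qquad \Phi(v)(u)=\pi(uv)\,.
\end{equation*}
Its kernel is $\g_+$-invariant. Suppose it is not zero, and let $v$ be a
non-zero homogeneous vector of least degree in it. Then $\g_+v=0$ and
$\pi(v)=0$, so $v$ has a non-zero symbol of order $-j$ for some $j\ge1$. The
modes $c_n$ with $c\in\g/\fb$, $n>0$ annihilate this symbol. But on
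$\gr V(\fb)$ they give all partial derivatives with respect to
$t^{-1}\fa[t^{-1}]$, a contradiction. Thus $\Phi$ is injective.

The algebra $U(\g_+)$ is a free $U(\fb_+)$-module with a homogeneous basis
indexed by the monomials in a basis of $\g_+/\fb_+$. Since
$\dim\g/\fb=\dim\fa$, the spaces $M$ and $V(\fb)$ have the same graded
dimension, and $\Phi$ is bijective. Let $v$ be such that $\Phi(v)$ sends $1$
to $v'$ and the other basis elements to $0$. Then $\pi(v)=v'$ and
$\pi(U(\g_+)v)\subset N(\g')\subset\ker\ep$. By \eqref{eq:N}, $v\in N(\g)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:iso}]
Lift finitely many homogeneous generators of $N(\g')$ by
Lemma~\ref{lem:lift}, and let $I\subset N(\g)$ be the ideal generated by the
lifts. Then $\gr I$ is an ideal of $V(\g')\otimes V(\fc)$ containing
$N(\g')\otimes V(\fc)$. The latter is the maximal graded ideal, by
Lemma~\ref{lem:N}b and Example~\ref{ex:heis}, so it contains $\gr N(\g)$.
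Therefore $I=N(\g)$.
\end{proof}

\begin{corollary}\label{cor:red}
If $N_k(\g)$ is finitely generated for all simple $\g$ and all $k$, then
$N(\g,B)$ is finitely generated for all finite-dimensional $\g$ and all $B$.
\end{corollary}
\begin{proof}
We use induction on $\dim\g$. The kernel of $V(\g)\to V(\g/\ker B)$ is
generated by $\ker B$, so we may assume that $B$ is non-degenerate. We may
also assume that $\g$ is neither simple nor abelian. Then a minimal non-zero
ideal $\fa$ is proper, and $\fa\cap\fa^\perp$ is either $0$ or $\fa$. In the
first case we apply Lemma~\ref{lem:N}b, and in the second
Proposition~\ref{prop:iso}.
\end{proof}

\section{Cells and the $W$-Graph}\label{sec:cells}

Let $W$ be an irreducible affine Weyl group with simple reflections
$S=\Sf\cup\{s_0\}$, where $\Sf$ generates the finite Weyl group $\Wf$. Denote
by $\fW$ the set of $w\in W$ with $sw>w$ for all $s\in\Sf$, and let
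$\fWf=\fW\cap(\fW)^{-1}$.

We use the conventions of \cite{L2}, with equal parameters. The Hecke algebra
has a standard basis $T_w$, with $(T_s-v)(T_s+v^{-1})=0$, and a
Kazhdan--Lusztig basis $C_w=\sum_{u\le w}p_{u,w}T_u$, where $p_{w,w}=1$ and
$p_{u,w}\in v^{-1}\ZZ[v^{-1}]$ for $u<w$. Write
\begin{equation*}
C_xC_y=\sum_z h_{x,y,z}\,C_z\,.
\end{equation*}
All $p_{u,w}$ and $h_{x,y,z}$ have non-negative coefficients. Let $\mu(x,y)$
be the coefficient of $v^{-1}$ in $p_{x,y}+p_{y,x}$; the pairs with
$\mu(x,y)\ne0$ are the edges of the \emph{$W$-graph}. Lusztig's function is
$\af(z)=\max_{x,y}\deg h_{x,y,z}$.

\begin{theorem}\label{thm:mu}
For every $x\in\fW$ there are only finitely many $y\in\fW$ such that
$\mu(x,y)\ne0$ and $\af(y)\ge\af(x)$.
\end{theorem}

Let $\ga_{x,y}^z$ be the coefficient of $v^{\af(z)}$ in $h_{x,y,z}$. Put
$\De(z)=-\deg p_{1,z}$ and
\begin{equation*}
\D_i=\{z\in W\mid \De(z)=\af(z)+i\}\,.
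\end{equation*}
We need the following results of Lusztig \cite[Chapters 13--15, 18]{L2}.
\begin{enumerate}
\item[(a)] $\De(z)\ge\af(z)$. The set $\D_0$ is finite, and $d=d^{-1}$ for
$d\in\D_0$.
\item[(b)] If $h_{x,y,z}\ne0$, then $\af(z)\ge\af(x)$ and $\af(z)\ge\af(y)$.
The function $\af$ is constant on two-sided cells, and $z$, $z^{-1}$ lie in
the same two-sided cell.
\item[(c)] If $\ga_{x,y}^z\ne0$, then $x,y,z$ lie in one two-sided cell, $z$
has the same left descents as $x$, and $z$ has the same right descents as $y$.
If moreover $z\in\D_0$, then $y=x^{-1}$.
\item[(d)] $\ga^z_{x,y^{-1}}=\ga^y_{z^{-1},x}$.
\item[(e)] For every $y$ there is $d\in\D_0$ such that
$\ga^z_{d,y}=\delta_{y,z}$ for all $z$. If $y\in\D_0$, then $d=y$.
\item[(f)] If $\af(u)=\af(z)$, then
$\sum_w h_{x,u,w}\,\ga^z_{w,y}=\sum_w h_{x,w,z}\,\ga^w_{u,y}$ for all $x,y$.
\end{enumerate}
(Formula (f) is the leading coefficient of property P15 of \cite{L2}.)

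The coefficient of $T_1$ in $T_uT_{w^{-1}}$ is $\delta_{u,w}$. Hence the
coefficient of $T_1$ in $C_xC_{y^{-1}}$ is $\sum_u p_{u,x}p_{u,y}$, and we get
\begin{equation}\label{eq:mu}
\mu(x,y)=\text{coefficient of $v^{-1}$ in }\;
\sum_z h_{x,y^{-1},z}\,p_{1,z}\,.
\end{equation}
Only $z\in\D_0\cup\D_1$ can contribute. This formula is due to Springer, and
its use for comparing $\mu$ with $\af$ is taken from \cite{SX}. We first
consider $z\in\D_0$.

\begin{lemma}\label{lem:D0}
Let $\af(y)\ge\af(x)$, $z\in\D_0$ and $\deg h_{x,y^{-1},z}\ge\af(z)-1$. Then
$h_{x,d,y}\ne0$ for some $d\in\D_0$.
\end{lemma}
\begin{proof}
Put $a=\af(z)$. By (b), $a\ge\af(y)$. Suppose that $a>\af(y)$, so that also
$a>\af(x)$. The coefficient of $C_z$ in $C_xC_{y^{-1}}C_z$ is
\begin{equation*}
\sum_w h_{x,y^{-1},w}\,h_{w,z,z}=\sum_u h_{y^{-1},z,u}\,h_{x,u,z}\,.
\end{equation*}
By (e), the term $w=z$ has degree at least $2a-1$, and by positivity so does
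the whole sum. On the right, every non-zero term has $\af(u)=a$ by (b), and
both of its factors have degree at most $a-1$ by (c). This is a contradiction.

Hence $\af(z)=\af(y)$. Choose $d$ as in (e) for the element $y^{-1}$. Then
$\af(d)=\af(z)$, and (f) and (c) give
\begin{equation*}
0\ne h_{x,y^{-1},z}=\sum_w h_{x,d,w}\,\ga^z_{w,y^{-1}}
=h_{x,d,y}\,\ga^z_{y,y^{-1}}\,.\qedhere
\end{equation*}
\end{proof}

For $\D_1$ we use geometry. Let $G$ be a simply connected simple group with
affine Weyl group $W$, and let $\mathcal P$ be the category of
Iwahori-equivariant perverse sheaves on its affine flag variety, with
coefficients in $\overline{\QQ}_\ell$. Its simple objects $\IC_w$ are indexed
by $W$, and $\dim\Ext^1(\IC_u,\IC_w)=\mu(u,w)$ for $u\ne w$. Let $\N$ be the
nilpotent cone of the dual group $G^\vee$. The simple $G^\vee$-equivariant
perverse coherent sheaves on $\N$ are the minimal extensions $\IC(O,\E)$ of
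irreducible equivariant vector bundles $\E$ on orbits $O$, placed in degree
$\frac12\operatorname{codim}O$ (see \cite{AB}).

\begin{theorem}[Bezrukavnikov \cite{B}]\label{thm:bez}
The quotient of $\mathcal P$ by the Serre subcategory generated by the $\IC_w$
with $w\notin\fWf$ is equivalent to the category of equivariant perverse
coherent sheaves on $\N$. If\/ $\IC_w$, $w\in\fWf$, corresponds to
$\IC(O_w,\E_w)$, then the orbit $O_w$ depends only on the two-sided cell
of $w$.
\end{theorem}

\begin{lemma}\label{lem:coh}
For every $d\in\fWf$ there are only finitely many $w\in\fWf$ in the two-sided
cell of $d$ such that $\mu(d,w)\ne0$.
\end{lemma}
\begin{proof}
For such $w$, take a non-split extension in $\mathcal P$ with subobject
$\IC_w$ and quotient $\IC_d$. Neither of its composition factors lies in the
Serre subcategory, so it stays non-split in the quotient category. With
$O=O_d$, we obtain a non-split exact sequence
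\begin{equation*}
0\to\IC(O,\E_w)\to\mathcal F\to\IC(O,\E_d)\to0\,.
\end{equation*}
Let $U=\N\setminus(\overline O\setminus O)$. Restriction to $U$ is fully
faithful on perverse coherent sheaves having no non-zero subobjects or
quotients supported outside $U$ \cite[Sec.~4]{AB}. Thus we get a non-split
extension $0\to\E_w\to\mathcal G\to\E_d\to0$ of equivariant coherent sheaves
on $U$.

Let $\mathcal I$ be the ideal of the closed orbit $O\subset U$. Denote by $Z$
the stabilizer of a point of $O$, and by $E_w$, $E_d$, $K$ the fibers of
$\E_w$, $\E_d$, $\mathcal I/\mathcal I^2$ at that point. If
$\mathcal I\mathcal G\ne0$, then the irreducible $Z$-module $E_w$ is a
quotient of $K\otimes E_d$. If $\mathcal I\mathcal G=0$, then $\mathcal G$ is
a vector bundle on $O$, whose fiber is a non-split extension of $Z$-modules.
The Lie algebra $\fn$ of the unipotent radical of $Z$ acts non-trivially on
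this fiber and trivially on $E_w$ and $E_d$, so $E_w$ is a quotient of
$\fn\otimes E_d$.

In both cases $E_w$ is a composition factor of the finite-dimensional module
$(K\oplus\fn)\otimes E_d$, which does not depend on $w$. Since $E_w$
determines $w$, the lemma follows.
\end{proof}

\begin{lemma}\label{lem:D1}
The set $\D_1\cap\fWf$ is finite.
\end{lemma}
\begin{proof}
Let $z$ be in this set, and choose $d\in\D_0$ with $\ga^z_{d,z}=1$. By (c),
$d$ lies in $\fW$ and in the two-sided cell of $z$. Since $d=d^{-1}$, it lies
in $\fWf$. The product $h_{d,z,z}\,p_{1,z}$ has degree $-1$, so \eqref{eq:mu}
and positivity give $\mu(d,z^{-1})\ne0$. It remains to apply
Lemma~\ref{lem:coh} to each of the finitely many $d\in\D_0\cap\fWf$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:mu}]
If $\mu(x,y)\ne0$, then by \eqref{eq:mu} there is $z$ with
$\deg h_{x,y^{-1},z}\ge\De(z)-1$. By (a), $z\in\D_0\cup\D_1$. If $z\in\D_0$,
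then by Lemma~\ref{lem:D0} the element $C_y$ occurs in one of the finitely
many products $C_xC_d$, $d\in\D_0$. If $z\in\D_1$, then
$\ga^z_{x,y^{-1}}\ne0$. Since $x,y\in\fW$, property (c) shows that
$z\in\fWf$. By (d) and Lemma~\ref{lem:D1}, $C_y$ occurs in one of the finitely
many products $C_{z^{-1}}C_x$, $z\in\D_1\cap\fWf$.
\end{proof}

\section{Cells and the Vacuum}\label{sec:vac}

In this section $\g$ is simple and $k+h^\vee=p/q$, where $p$ and $q$ are
coprime positive integers. We extend $\hat\g$ by the degree derivation, so
that $V^k(\g)$ has highest weight $k\Lambda_0$, and write
$w\cdot\la=w(\la+\hat\rho)-\hat\rho$, where $\hat\rho=\rho+h^\vee\Lambda_0$.

Let $W$ be the integral Weyl group of $k\Lambda_0$. It is generated by the
reflections in the real roots $\alpha+n\delta$ for which
$2np/(q(\alpha,\alpha))$ is an integer. Consider its action on the finite
parts $\eta$ of the real weights of level $p/q$. There it is the group
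generated by the reflections in the hyperplanes
\begin{equation}\label{eq:hyp}
\langle\eta,\alpha^\vee\rangle\in p_\alpha\ZZ\,,\qquad
p_\alpha=\begin{cases}
rp & \text{if $\alpha$ is short and $\gcd(q,r)=1$},\\
p & \text{otherwise}.
\end{cases}
\end{equation}
Thus $W$ is an irreducible affine Weyl group, and $\Wf$ is the Weyl group of
$\g$. The fundamental alcove $A$ is the dominant alcove with vertex $0$, and
$\fW$ consists of those $w$ for which $wA$ lies in the dominant chamber.

Let $\xi$ be the point of $W\rho$ in the closure of $A$, and let $\la$ be the
weight in $W\cdot k\Lambda_0$ such that $\la+\hat\rho$ has finite part $\xi$.
Then $\la$ is dominant with respect to $W$. Its stabilizer is that of $\xi$,
a finite parabolic subgroup $W_J$. Put
\begin{align*}
X&=\{w\in W\mid w \text{ is the longest element of } wW_J\}\,,\\
Y&=\{y\in X\mid y\xi \text{ is strictly dominant}\}\,.
\end{align*}
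The irreducible subquotients of $V^k(\g)$ lie in the block of $\la$ and are
$\g$-integrable, so they are of the form $L(y\cdot\la)$ with $y\in Y$. Note
that $Y\subset\fW$. Since $W$ preserves the norm,
\begin{equation}\label{eq:wt}
y\cdot\la=k\Lambda_0+\nu_y-n_y\delta\,,\qquad\text{where}\quad
\nu_y=y\xi-\rho\,,\quad n_y=\frac{q}{2p}\,(\nu_y,\nu_y+2\rho)\,.
\end{equation}
From now on, $x$ denotes the element of $Y$ with $x\xi=\rho$, so that
$L(x\cdot\la)=L_k(\g)$.

\begin{proposition}\label{prop:top}
We have $\af(y)\ge\af(x)$ for all $y\in Y$.
\end{proposition}
\begin{proof}
We adapt the argument by which Ostrik \cite{O} relates tensor products to
cells. Let $c_w\in\QQ[W]$ be the specialization of $C_w$ at $v=1$, and let
$\bar c_w$ be its image in the right $W$-module
\begin{equation*}
M=\QQ[W]\Big/\sum_{s\in\Sf}(1+s)\,\QQ[W]\,.
\end{equation*}
The $\bar c_w$ with $w\in\fW$ form a basis of $M$, and the other $\bar c_w$
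vanish. By (b), the submodule $\bar c_x\QQ[W]$ is contained in the span of the
$\bar c_w$ with $\af(w)\ge\af(x)$. So it suffices to show that it contains
$\bar c_y$ for all $y\in Y$.

Let $e=\sum_{u\in W_J}u$, and identify $\QQ[W]e$ with the permutation module
$\QQ[W\xi]$ by $we\mapsto[w\xi]$. Then $Me$ is the quotient of $\QQ[W\xi]$ by
the relations
\begin{equation}\label{eq:sgn}
[s\eta]=-[\eta]\,,\qquad s\in\Sf\,,
\end{equation}
and it has the basis $[y\xi]$, $y\in Y$. For $w\in X$, the element $c_w$ is a
linear combination of the $ue$ with $u\in X$, $u\le w$. In particular,
$\bar c_y\in Me$ for $y\in Y$.

We claim that $\bar c_x$ is a non-zero multiple of $[\rho]$. Let $u\in X$,
$u\le x$, and suppose $[u\xi]\ne0$ in $Me$. Then $u\xi=wy\xi$ for some
$w\in\Wf$ and $y\in Y$, whence $y\le wy\le u\le x$. Since $\la$ is dominant,
$y\cdot\la-k\Lambda_0$ is a sum of positive roots. By \eqref{eq:wt} this
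forces $n_y\le0$, hence $\nu_y=0$ and $y=x$. This proves the claim.

It remains to show that $[\rho]\,\QQ[W]$ contains $[y\xi]$ for every $y\in Y$.
In $\QQ[W\xi]$, the subspace $xe\,\QQ[W]e=(xex^{-1})\,\QQ[W]e$ consists of all
vectors fixed by the stabilizer $xW_Jx^{-1}$ of $\rho$. Let $m(\nu)$ be the
multiplicity of the weight $\nu$ in the irreducible $\g$-module of highest
weight $\nu_y$, and consider
\begin{equation*}
f=\sum_{\nu\,:\,\rho+\nu\in W\xi}m(\nu)\,[\rho+\nu]\in\QQ[W\xi]\,.
\end{equation*}
An element $w\in W$ fixing $\rho$ sends $\rho+\nu$ to $\rho+\bar w\nu$, where
$\bar w\in\Wf$ is its linear part. Hence it fixes $f$. By the Weyl character
formula, the sum of $m(\nu)[\rho+\nu]$ over all $\nu$ equals
$[\rho+\nu_y]=[y\xi]$ modulo the relations \eqref{eq:sgn}, imposed on the
whole weight lattice. These relations do not mix different $W$-orbits.
Therefore the image of $f$ in $Me$ is $[y\xi]$.
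\end{proof}

Together with Theorem~\ref{thm:mu}, this gives:

\begin{corollary}\label{cor:Y0}
The set $Y_0=\{y\in Y\mid\mu(x,y)\ne0\}$ is finite.
\end{corollary}

\section{Generators of the Maximal Ideal}\label{sec:gen}

We keep the notation of Section~\ref{sec:vac}. Modules at positive level may
have infinite length, so we pass to finite-dimensional algebras.

Since $\la$ is dominant, every $L(y\cdot\la)$, $y\in X$, has a projective
cover $P(y)$ in category $\mathcal O$, generated by one vector of weight
$y\cdot\la$. For $w\in X$ put
\begin{equation*}
P_w=\bigoplus_{y\in X,\;y\le w}P(y)\,,\qquad
A_w=\End(P_w)^{\mathrm{op}}\,,\qquad F_w=\Hom(P_w,-)\,.
\end{equation*}
The algebra $A_w$ is finite dimensional, and $F_w$ is an exact functor from
the block of $\la$ to finite-dimensional $A_w$-modules. The simple
$A_w$-modules are $S_y=F_wL(y\cdot\la)$ for $y\in X$, $y\le w$, and $F_wP(y)$
is the projective cover of $S_y$.

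\begin{theorem}[\cite{F,SVV}]\label{thm:ext}
For $y,z\in X$ with $y,z\le w$, one has
$\dim\Ext^1_{A_w}(S_y,S_z)=\mu(y,z)$.
\end{theorem}

Indeed, by Fiebig's theorem \cite{F}, a non-critical block with a dominant
weight depends only on the Coxeter system $W$ and the finite stabilizer $W_J$.
So it may be replaced by an integral block of an untwisted affine algebra. For
these, Shan, Varagnolo and Vasserot \cite{SVV} proved that $A_w$ is Koszul,
and is Koszul dual to a truncated regular parabolic block at negative level.
In the latter, $\Ext^1$ between simple modules is given by $\mu$, by the
localization theorem of \cite{KT}.

\begin{theorem}\label{thm:simple}
Let $\g$ be simple and $k+h^\vee=p/q$, with $p,q$ coprime positive integers.
There is a finite list $\nu_1,\dots,\nu_m$ of dominant integral weights,
depending only on $\g$, $p$ and $\gcd(q,r)$, such that the $\hat\g$-module
$N_k(\g)$ is generated by $m$ vectors of weights $\nu_i$ and degrees
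$q(\nu_i,\nu_i+2\rho)/2p$. The number $m$ is bounded by a constant depending
only on $\g$.
\end{theorem}
\begin{proof}
We take the list in which $\nu_y$ appears $\mu(x,y)$ times for each
$y\in Y_0$. It is finite by Corollary~\ref{cor:Y0}, and it is determined by
the arrangement \eqref{eq:hyp}.

Write $V=V^k(\g)$ and $N=N_k(\g)$. Call $w\in X$ \emph{large} if $w\ge x$ and
$w\ge y$ for all $y\in Y_0$. For large $w$, the module $F_wV$ is a quotient of
$F_wP(x)$, so $F_wN$ is its unique maximal submodule, with quotient $S_x$.
Hence the connecting map
\begin{equation*}
\Hom_{A_w}(F_wN,S_y)\to\Ext^1_{A_w}(S_x,S_y)
\end{equation*}
is injective. Its source is zero unless $y\in Y$. By Theorem~\ref{thm:ext},
there is a surjection $F_wP\to F_wN$, where
\begin{equation*}
P=\bigoplus_{y\in Y_0}P(y)^{\oplus\mu(x,y)}.
\end{equation*}
As $P$ is a sum of direct summands of $P_w$, this surjection is induced by a
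homomorphism $\phi_w\colon P\to N$.

Fix one large element $u$, and let $N'=\phi_u(P)$. Then $F_u(N/N')=0$, and in
particular $\Hom(P,N/N')=0$. Therefore $\phi_w(P)\subset N'$, and so
$F_w(N/N')=0$, for every large $w$. Every element of $X$ lies below a large
one. Thus $N/N'$ has no irreducible subquotients, and $N=N'$. By
\eqref{eq:wt}, the images of the generators of $P$ have the required weights
and degrees.

Finally, if $p$ is at least the Coxeter number of $\g$, then $\rho\in A$ and
$x=1$. Since $\mu(1,y)$ is $1$ for $y\in S$ and $0$ otherwise, we get
$Y_0=\{s_0\}$ and $m=1$. Only finitely many pairs $(p,\gcd(q,r))$ remain,
which gives the bound on $m$.
\end{proof}

\begin{example}
Let $\g=\mathfrak{sl}_3$ and $p=2$. Then $\xi=\rho$ and $x=s_0$. The elements
$s_0s_2s_1s_0$ and $s_0s_1s_2s_0$ belong to $Y_0$, with weights $3\omega_1$
and $3\omega_2$ and degree $3q$. For $k=-1$ they correspond to the two
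singular vectors of \cite{AP}. They lie in the two-sided cell of $x$ and come
from the $\D_1$-terms of \eqref{eq:mu}.
\end{example}

\begin{theorem}\label{thm:main}
For every finite-dimensional complex Lie algebra $\g$ and every invariant
symmetric bilinear form $B$ on it, the ideal $N(\g,B)$ of $V(\g,B)$ is
finitely generated. In particular, the vertex algebra $L(\g,B)$ is finitely
presented.
\end{theorem}
\begin{proof}
By Corollary~\ref{cor:red}, we may assume that $\g$ is simple. Then
Examples~\ref{ex:gen} and \ref{ex:crit} and Theorem~\ref{thm:simple} cover all
$k\in\CC$. For the last assertion, note that $V(\g,B)$ is the quotient of the
free vertex algebra \cite{R} on a basis of $\g$, with order of locality $2$,
by the finitely many relations $a_{(0)}b=[a,b]$ and $a_{(1)}b=B(a,b)\vac$.
\end{proof}

Let $\g$ be simple and $f\in\g$ be nilpotent. Denote by $H_f$ the functor of
quantum Hamiltonian reduction, so that $\mathcal W^k(\g,f)=H_f(V^k(\g))$ is
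the universal affine $W$-algebra.

\begin{corollary}\label{cor:W}
For $k\ne-h^\vee$, the vertex algebra $H_f(L_k(\g))$ is the quotient of
$\mathcal W^k(\g,f)$ by a finitely generated ideal.
\end{corollary}
\begin{proof}
On graded $\g[t]$-integrable modules of level $k$, the functor $H_f$ is exact
and takes finitely generated modules to finitely generated
$\mathcal W^k(\g,f)$-modules \cite[Sec.~4]{A}. Apply this to $N_k(\g)$, which
is a finitely generated $\hat\g$-module by Example~\ref{ex:gen} and
Theorem~\ref{thm:simple}.
\end{proof}

\begin{remark}
When $k\ne-h^\vee$ and $L_k(\g)$ is quasi-lisse, finite generation has a
shorter proof. Choose a finitely generated ideal $I\subset N_k(\g)$ having the
same image as $N_k(\g)$ in Zhu's $C_2$-algebra $S(\g)$. Then $V^k(\g)/I$ is
quasi-lisse, so it has finitely many irreducible ordinary modules \cite{AK},
and their lowest degrees bound the degrees of the remaining generators. This
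argument fails already for $L_{-1}(\mathfrak{sl}_3)$, which has infinitely
many irreducible ordinary modules \cite{AP}.
\end{remark}

Our proof depends on the generators being of degree one, and we do not know
the answer to the following.

\begin{question}
Is every simple, finitely strongly generated vertex operator algebra of CFT
type finitely presented?
\end{question}

\end{document}
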